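\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1:}\ }

\begin{document}

\begin{center}
{\Large\bf Lee classes on exact LCK manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
An LCK form $\omega$ with Lee form $\theta$ is called exact if
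$\omega=d\lambda-\theta\wedge\lambda$ for some 1-form $\lambda$. Ornea and
Verbitsky proved that the Lee classes of a compact LCK manifold with
potential, of dimension at least 3, form an open half-space in $H^1(M,\R)$.
We prove this for all compact exact LCK manifolds of dimension at least 2.
The main step is to show that such a manifold always carries an LCK metric
with potential. As an application we prove Ugarte's conjecture on LCK
nilmanifolds, without assuming that the complex structure is invariant.
\end{abstract}

\tableofcontents

\section{Introduction}

A Hermitian form $\omega$ on a complex manifold $M$ is {\em locally
conformally K\"ahler} (LCK) if $d\omega=\theta\wedge\omega$ for a closed
1-form $\theta$, the {\em Lee form}. Two topological invariants are attached
to it. One is the {\em Lee class} $[\theta]\in H^1(M,\R)$. The other is the
{\em Morse--Novikov class} $[\omega]\in H^2_\theta(M)$, in the cohomology of
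$d_\theta:=d-\theta\wedge$. We call $\omega$ {\em exact} if $[\omega]=0$.
An LCK form {\em with potential} is one which is $dd^c$ of a positive
automorphic function on the K\"ahler cover. Every such form is exact.

The set of all Lee classes on a compact complex manifold is known in a few
cases. Tsukada \cite{Ts} showed that it is an open half-space on a Vaisman
manifold. Ornea and Verbitsky \cite{OV3} extended this to LCK manifolds with
potential of dimension at least 3. On surfaces with $b_1=1$ it is open or a
point \cite{AD}, and it is a point on the Inoue surfaces $S^0$ \cite{Ot}.
Recently Pan--Sheng--You \cite{PSY} and Gentili--Otiman \cite{GO} proved that
Lee classes have positive degree for every Gauduchon metric. Thus they are
always {\em contained} in an open half-space. The Inoue surfaces show that
some hypothesis is needed for them to fill it.

In this paper we replace the analytic hypothesis of \cite{OV3} by the
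topological condition $[\omega]=0$ (Theorem \ref{main}):

\begin{quote}\em
On a compact exact LCK manifold of dimension at least $2$, the Lee classes
form an open half-space in $H^1(M,\R)$, and each of them is the Lee class of
an LCK structure with potential.
\end{quote}

The existence of a potential would be immediate from a $dd^c$-lemma for
$d_\theta$, a possibility raised in \cite{OV1}. That lemma was disproved by
Goto \cite{Go}, and even Hopf manifolds carry exact LCK metrics without a
potential \cite{I2}. So the metric has to be changed. Earlier positive
results assume a holomorphic torus action (see \cite{I1}), or the vanishing
of $H^1$ of the weight bundle \cite{OV1}, or that some other metric already
has a potential \cite{OVV}. We need no assumption of this kind, and none on
the LCK rank.

The new part of the proof is the construction of one LCK structure with
potential (Theorem \ref{potential}). After that we use \cite{OV3}, which we
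do not reprove. For surfaces with $b_1>1$ we use their classification.

Exactness can often be read off the homotopy type of $M$. For instance, the
theorem applies to every LCK manifold homotopy equivalent to
$S^1\times S^{2n-1}$ or to a nilmanifold. Ugarte \cite{U} conjectured that an
LCK nilmanifold is a quotient of the product of a Heisenberg group with $\R$.
This was proved by Sawai \cite{Sa} for invariant complex structures and by
Bazzoni \cite{Ba} for Vaisman structures. Our theorem reduces the general
case to Bazzoni's (Corollary \ref{nil}).

The construction goes as follows. A primitive of $\omega$ defines a positive
line bundle on the K\"ahler cover, asymptotically trivial in the direction
in which the metric shrinks. This bundle has many holomorphic sections
(Section \ref{S4}). Along a subvariety of $M$, either their leading terms are
automorphic holomorphic functions, or they all vanish to infinite order
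(Section \ref{S5}). A capacity estimate on a closed positive current excludes
the second case (Section \ref{S6}). The potential is then built by induction
on subvarieties (Section \ref{S7}).

Several tools are borrowed. The Fourier--Laplace analysis of periodic ends is
due to Taubes \cite{Ta}. Weighted Dolbeault theory and asymptotically trivial
line bundles on cyclic covers are also used in the recent work on class VII
surfaces \cite{Op,Li}. Section \ref{S4} combines peak sections \cite{Ti} with
the trace argument of Atiyah and Connes \cite{At,Co}. A bounded primitive is
used to obtain a Poincar\'e inequality as in \cite{Gro}, and the final
induction is modelled on Grauert's ampleness criterion \cite{Gra}.

\medskip
\noindent{\bf Conventions:} $M$ is a compact connected complex manifold of
dimension $n\geq2$, and Lee classes are non-zero. We normalize
$dd^c=i\partial\db$, and write psh for plurisubharmonic. A real 2-form is
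{\em taming} if it is positive on all complex tangent lines. We fix a smooth
non-increasing function $\kappa$ on $\R$, equal to 1 on $(-\infty,0]$ and to
0 on $[1,\infty)$. The letter $C$ denotes constants which may change from
line to line. For standard facts on currents and psh functions, see \cite{D}.

\section{Exact LCK manifolds}

\subsection{Definitions. Weights}

\begin{definition}
An LCK structure $(\theta,\omega)$ is {\bf exact} if
$\omega=d\lambda-\theta\wedge\lambda$ for a real 1-form $\lambda$.
\end{definition}

Up to the end of Section \ref{S7} we fix such a structure. Exactness is
conformally invariant, so by Gauduchon's theorem we may assume that
$dd^c\omega^{n-1}=0$.

Let $\pi:X\to M$ be the smallest cover on which $\theta$ is exact, and write
$\theta=-d\tau$. Then
\[ \tilde\omega:=e^\tau\omega=d(e^\tau\lambda) \]
is a K\"ahler form on $X$. The deck group $\Gamma$ acts by
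$\tau\circ g=\tau+\ell(g)$, where $\ell:\Gamma\to\R$ is injective. Hence
$\Gamma\cong\Z^k$; the number $k$ is the {\bf LCK rank}. Put
\[ \Lambda=\operatorname{Hom}(\Gamma,\Z),\qquad V=\Lambda\otimes\R,\qquad
   V_\C=\Lambda\otimes\C . \]
Choose smooth functions $\tau_\zeta$ on $X$, $\C$-linear in $\zeta\in V_\C$
and real for $\zeta\in V$, such that $\tau_\zeta\circ g=\tau_\zeta+\zeta(g)$
and $\tau_\ell=\tau$.

\begin{definition}
A form or current $\beta$ on $X$ has {\bf weight} $\zeta\in V_\C$ if
$g^*\beta=e^{\zeta(g)}\beta$ for all $g\in\Gamma$.
\end{definition}

Forms of weight $\zeta$ are forms on $M$ with values in a flat line bundle
$L_\zeta$, which depends only on $\zeta$ modulo $2\pi i\Lambda$. An
{\bf LCK potential} is a smooth, positive, strictly psh function $\phi$ on a
cover of $M$ which the deck group multiplies by constants. It defines the
exact LCK form $\phi^{-1}dd^c\phi$, with Lee form $-d\log\phi$.

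\begin{lemma}\label{nontrivial}
Let $Z\subset M$ be an irreducible subvariety of positive dimension, and
$Z^\circ$ a non-empty Zariski open subset of its smooth part. Then
$\theta|_{Z^\circ}$ is not exact. In particular, $M$ contains no rational
curves.
\end{lemma}

\begin{proof}
Let $Z'\to Z$ be a resolution which is an isomorphism over $Z^\circ$. The map
$\pi_1(Z^\circ)\to\pi_1(Z')$ is onto, so if $\theta|_{Z^\circ}$ is exact,
then $\theta=d\psi$ on $Z'$. The top power of
$e^{-\psi}\omega=d(e^{-\psi}\lambda)$ is then an exact form with positive
integral over $Z'$, which is absurd.
\end{proof}

\subsection{Two known results}

Let $H^{1,0}(M)$ be the space of closed holomorphic 1-forms. The sum
$H^{1,0}(M)\oplus\overline{H^{1,0}(M)}$ injects into $H^1(M,\C)$; denote its
real part by $K\subset H^1(M,\R)$.

\begin{theorem}\label{known}
(\cite[Lemma 2.12, Theorem 6.1, Proposition 8.1, Theorem 8.4]{OV3}; \cite{Ts}
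for Vaisman manifolds.)
\begin{description}
\item[(i)] No Lee class lies in $K$.
\item[(ii)] If $\theta'$ is the Lee form of an LCK structure with potential,
then $-[\theta']$ is not a Lee class.
\item[(iii)] If, moreover, $n\geq3$ or this structure is Vaisman, then
$H^1(M,\R)=K\oplus\R[\theta']$, and every class in $K+\R^{>0}[\theta']$ is
the Lee class of an LCK structure with potential.
\end{description}
\end{theorem}

\begin{theorem}\label{psef}
(\cite{PSY}, \cite[Theorem 1.1]{GO}.) On a compact LCK manifold the
Bott--Chern class of $d^c\theta=dd^c\tau$ is pseudoeffective. In other words,
there is a psh function $u\not\equiv-\infty$ on $X$ such that
$u\circ g=u+\ell(g)$ for all $g\in\Gamma$.
\end{theorem}

Theorem \ref{psef} is used only in Proposition \ref{noalpha}, which is not
needed when $k=1$.

\section{Cohomology of flat line bundles}

Let $\Delta=\operatorname{tr}_\omega dd^c$, and
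$\Delta_\zeta=e^{-\tau_\zeta}\Delta e^{\tau_\zeta}$. This is a holomorphic
family of elliptic operators of index 0 on $C^\infty(M,\C)$. The Gauduchon
condition reads
\begin{equation}\label{gaud}
dd^c\tau\wedge\omega^{n-1}=(n-1)\,d\tau\wedge d^c\tau\wedge\omega^{n-1}.
\end{equation}

\begin{lemma}\label{basic}
Let $\Re\zeta=b\ell$ with $b\in\R$.
\begin{description}
\item[(i)] If $1-n<b<0$, then $\Delta_\zeta$ is invertible.
\item[(ii)] For each holomorphic vector bundle $E$ on $M$, one has
$H^0(M,E\otimes L_\zeta)=0$ when $b\ll0$.
\item[(iii)] If $b\leq0$ and $H^0(M,L_\zeta)\neq0$, then
$\zeta\in2\pi i\Lambda$.
\end{description}
\end{lemma}

\begin{proof}
(i) By \eqref{gaud}, the function $e^{b\tau}$ is superharmonic and not
harmonic. Let $f$ be harmonic of weight $\zeta$, and
$C=\max_M|f|e^{-b\tau}$. The subharmonic function $|f|-Ce^{b\tau}$ attains
its maximum 0, hence vanishes. So $Ce^{b\tau}$ is subharmonic, and $C=0$.

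(ii) A non-zero section $s$ of weight $\zeta$ satisfies
$dd^c\log|s|\geq-C\omega$, where $C$ depends only on a metric on $E$. As
$\log|s|-b\tau$ is a function on $M$, integration against $\omega^{n-1}$
gives $b\int_Mdd^c\tau\wedge\omega^{n-1}\geq-C\int_M\omega^n$. The integral
on the left is positive by \eqref{gaud}.

(iii) Now $C=0$, so $b=0$. Then $|s|$ descends to $M$, and $s$ is constant.
\end{proof}

\begin{proposition}\label{noalpha}
Let $n\geq3$ and $\Re\zeta=(1-\frac n2)\ell$. Then every closed holomorphic
1-form $\alpha$ of weight $\zeta$ vanishes.
\end{proposition}

\begin{proof}
Suppose $\alpha\neq0$. The closed semipositive form
$\eta=i\alpha\wedge\bar\alpha$ has weight $(2-n)\ell$. Take $u$ as in Theorem
\ref{psef}.

\step1 We show that $u$ is constant on the leaves of $\ker\alpha$. Both
$d^cu$ and the closed form $\eta\wedge\tilde\omega^{n-2}$ descend to $M$.
Hence $\int_Mdd^cu\wedge\eta\wedge\tilde\omega^{n-2}=0$, and by positivity
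$dd^cu\wedge\eta=0$.

If $\psi$ is convex on $\R$ and affine near $-\infty$, then $\psi(u)+Cu$ is
psh for large $C$, so $dd^c\psi(u)\wedge\eta\geq0$. Since $u\in L^2_{loc}$,
we get in the limit that the closed current $T=dd^c(u^2)\wedge\eta$ is
positive. It has weight $(2-n)\ell$, because $dd^cu\wedge\eta=0$. The measure
\[ T\wedge\tilde\omega^{n-2}=d(T\wedge e^\tau\lambda\wedge\tilde\omega^{n-3}) \]
is exact on $M$, so $T=0$. In a chart where $\alpha=dz_1$, both $u$ and $u^2$
are therefore pluriharmonic on almost every slice $z_1=\text{const}$. So $u$
is constant on almost every slice and, being psh, depends only on $z_1$.

Near an arbitrary point $x$, write $\alpha=d(w^p)$, where the germ $w$
vanishes at $x$ and is not a proper power. The Milnor fibres of such a germ
are connected \cite{MM}. Hence $u=U(w)$ off $\{w=0\}$, with $U$ subharmonic
and bounded above on a punctured disc. Then $U$ extends to the disc, and
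$u=U(w)$ near $x$.

\step2 We show that all Lelong numbers of $u$ vanish. Suppose that the one at
$x$ is positive. Restricting to a generic line through $x$, we see that $U$
has positive Lelong number at 0. So $dd^cu$ has mass on $\{w=0\}$. By Siu's
analyticity theorem, there is an irreducible hypersurface $Z\subset M$ whose
preimage contains a component of this germ. The restriction of $\alpha$ to
$\pi^{-1}(Z)$ is zero.

Let $q-1$ be the order of vanishing of $\alpha$ along $Z$. Over a Zariski
open set $Z^\circ$, the local primitive of $\alpha$ vanishing on $Z$ is
$y^q$, where $y$ is a local coordinate defining $Z$, and $u=U_1(y)$. By Lemma
\ref{nontrivial}, there is a loop in $Z^\circ$ whose class $g\in\Gamma$ has
$\ell(g)>0$. Continue $y$ along a lift of this loop; the identity $u=U_1(y)$
persists. Comparing the two endpoints gives $y\circ g=\rho y$ with
$\rho^q=e^{\zeta(g)}$, and hence
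\[ U_1(\rho y)=U_1(y)+\ell(g). \]
Since $|\rho|<1$, this makes $U_1$ unbounded above near 0, a contradiction.

\step3 By Skoda's theorem, $e^{-u}$ is locally integrable. The current
$e^{-u}\eta$ is closed, being locally the increasing limit of the closed
forms $e^{-U_j(w)}\eta$, where $U_j\searrow U$ are smooth. Thus the non-zero
positive measure
\[ e^{-u}\eta\wedge\tilde\omega^{n-1}
   =d(e^{-u}\eta\wedge e^\tau\lambda\wedge\tilde\omega^{n-2}) \]
is the differential of a current of weight 0, that is, of a current on $M$.
This is impossible.
\end{proof}

\begin{proposition}\label{H1}
Suppose that $k=1$ or $n\geq3$. Then there is $A\in\R$, with $A>0$ if $k=1$,
such that $H^1(M,L_\zeta)=0$ whenever $\Re\zeta=A\ell$.
\end{proposition}

\begin{proof}
Let $\Re\zeta=(1-\frac n2)\ell$, and suppose that $\Delta_\zeta$ is
invertible. Then each class in $H^1(M,L_\zeta)$ contains a $\db$-closed
$(0,1)$-form $\beta$ for which $d\beta=\partial\beta$ is primitive. The form
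$\beta\wedge d\bar\beta\wedge\tilde\omega^{n-2}$ has weight 0, so
$\int_Md\beta\wedge d\bar\beta\wedge\tilde\omega^{n-2}=0$. By the
Hodge--Riemann relations, $d\beta=0$. So $\bar\beta$ is a closed holomorphic
1-form of weight $\bar\zeta$.

If $k\geq2$, we take $A=1-\frac n2$ and apply Lemma \ref{basic} (i) and
Proposition \ref{noalpha}.

Let $k=1$. By Lemma \ref{basic}, the analytic Fredholm theorem and
semicontinuity, the $\zeta$ for which $\Delta_\zeta$ is not invertible or
$H^0(M,\Omega^1\otimes L_{\bar\zeta})\neq0$ form a discrete subset of
$V_\C\cong\C$. Hence $H^1(M,L_\zeta)=0$ for some $\zeta$, and then for all
$\zeta$ outside a discrete set. All but countably many $A>0$ will do.
\end{proof}

Up to the end of Section \ref{S7} we assume that $k=1$ or $n\geq3$, and we
fix this $A$.

\section{Holomorphic sections on the K\"ahler cover}\label{S4}

For $c\in\R$, let $\cL_c$ be the trivial Hermitian line bundle on $X$ with
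the connection $d-ie^{\tau+c}\lambda$. Its curvature form is
$e^c\tilde\omega$, so
\[ \db_c=\db-ie^{\tau+c}\lambda^{0,1} \]
is a holomorphic structure. A holomorphic section satisfies
$dd^c\log|s|^2\geq-e^{\tau+c}\omega$. Note that
$g^*\cL_c=\cL_{c+\ell(g)}$.

\begin{definition}
A holomorphic section $s$ of some $\cL_c$ is {\bf tempered} if
$\int_{\tau\leq T}|s|^2e^{-2A\tau}\omega^n<\infty$ for all $T$.
\end{definition}

By interior elliptic estimates, all derivatives of a tempered section,
measured with $\omega$, satisfy the same condition.

\begin{proposition}\label{sections}
For each $x\in X$ there is a tempered section $s$ with $s(x)\neq0$.
\end{proposition}

\begin{proof}
Write $t=\tau+c$. Fix smooth functions $p,q$ on $\R$ such that
$(p,q)=(0,-2At)$ for $t\leq0$ and $(p,q)=(t,0)$ for $t\geq1$. We use the
complete metric $e^{p(t)}\omega$ on $X$ and the weight $e^{q(t)}$ on $\cL_c$.
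Let $\Box^0_c$ and $\Box^1_c$ be the self-adjoint Dolbeault Laplacians on
sections and on $(0,1)$-forms. The map $g^*$ identifies the data for $c$
with the data for $c+\ell(g)$.

\step1 There are constants $T,C_0$, independent of $c$, such that
\begin{equation}\label{fund}
\|\beta\|^2\leq C_0\bigl(\|\db_c\beta\|^2+\|\db_c^*\beta\|^2
 +\|1_{\{|t|\leq T\}}\beta\|^2\bigr)
\end{equation}
for all $(0,1)$-forms $\beta$ in the form domain. By completeness we may take
$\beta$ smooth with compact support. Using a partition of unity in $t$, it
suffices to prove the estimate without its last term when $\beta$ is
supported in $\{t\geq T-1\}$ or in $\{t\leq1-T\}$.

On the first set the metric is K\"ahler and equals the curvature of $\cL_c$.
Its Ricci form descends to $M$, and so has norm $O(e^{-t})$. For large $T$
the estimate follows from the Bochner--Kodaira formula.

On the second set $\db_c-\db$ is of order zero and has norm $O(e^{-T})$. So
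it suffices to treat $\db$, with the metric $\omega$ and the weight
$e^{-2A\tau}$. For $\zeta\in A\ell+iV$, the form
$\sum_ge^{-\zeta(g)}g^*\beta$ has weight $\zeta$, and this transformation
commutes with $\db$ and $\db^*$. By Proposition \ref{H1} and compactness of
$iV/2\pi i\Lambda$, the Laplacians on $L_\zeta$-valued $(0,1)$-forms on $M$
have a common positive lower bound. Integrating over this torus and using
Parseval's identity gives the estimate.

\step2 When $k\geq2$, the set $\{|t|\leq T\}$ is not compact, and $\db_c$
need not have closed range. We bound the small spectrum on average instead.
Put $\epsilon=1/(2C_0)$. Let $P_c$ be the spectral projection of $\Box_c^0$
for $(0,\epsilon]$, and $\Pi_c$ that of $\Box^1_c$ for $[0,\epsilon]$.

Let $F$ be a relatively compact fundamental domain of $\Gamma$ containing
$x$ in its interior. For a measurable $\Gamma$-equivariant family of bounded
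operators $B=(B_c)$, define, with Hilbert--Schmidt norms,
\[ \|B\|_2^2=\int_\R\|B_c1_F\|_{HS}^2\,dc
  =\sum_{g\in\Gamma}\int_\R\|1_{gF}B_c1_F\|^2_{HS}\,dc . \]
Moving the $g$-th term by $g^{-1}$ only translates $c$. Therefore
$\|B\|_2=\|B^*\|_2$. All families used below are measurable, because the
Laplacians have the compactly supported smooth forms as a common core and
their coefficients depend smoothly on $c$.

By \eqref{fund}, $\|\beta\|^2\leq2C_0\|1_{\{|t|\leq T\}}\beta\|^2$ on the
image of $\Pi_c$. Hence
\[ \|\Pi\|_2^2\leq2C_0\|1_{\{|t|\leq T\}}\Pi\|_2^2
   =2C_0\|\Pi1_{\{|t|\leq T\}}\|_2^2<\infty . \]
Indeed, $F\cap\{|t|\leq T\}$ is empty for large $|c|$, and for bounded $c$
elliptic estimates give $\sup_F|\beta|\leq C\|\beta\|$ on the image of
$\Pi_c$. The partial isometry $J_c$ in the polar decomposition of $\db_cP_c$
satisfies $J_c^*J_c=P_c$ and $J_cJ_c^*\leq\Pi_c$. Thus
\[ \|P\|_2=\|J\|_2=\|J^*\|_2\leq\|\Pi\|_2<\infty , \]
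and $\|P_c1_F\|_{HS}\to0$ along some sequence $c\to+\infty$.

\step3 Near $x$, solve $\db\psi=ie^\tau\lambda^{0,1}$. Then
$dd^c(2\Re\psi)=-\tilde\omega$. After subtracting a holomorphic polynomial,
we have $\psi(x)=0$ and $2\Re\psi=-|z|^2+O(|z|^3)$ in suitable coordinates
centred at $x$. Let $\sigma_c$ be the local holomorphic section
$\exp(e^c\psi)$ of $\cL_c$, multiplied by a fixed cutoff function equal to 1
near $x$ and supported in a small ball inside $F$. As $c\to+\infty$, the norm
$\|\sigma_c\|$ stays bounded and $\|\db_c\sigma_c\|\to0$.

The projection $s_c$ of $\sigma_c$ to $\ker\Box^0_c$ is a tempered section,
and along our sequence
\[ \|\sigma_c-s_c\|\leq\|P_c1_F\|_{HS}\|\sigma_c\|
   +\epsilon^{-1/2}\|\db_c\sigma_c\|\longrightarrow0 . \]
The mean value inequality on the ball $|z|<e^{-c/2}$, which has radius about
1 for $e^t\omega$, gives $s_c(x)\to1$.
\end{proof}

\section{Leading terms and automorphic functions}\label{S5}

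A function on a reduced complex space is {\em c-holomorphic} if it is
continuous, and holomorphic on the smooth part. These are the holomorphic
functions on the weak normalization. Their level sets are analytic, and their
restrictions to analytic subsets are again c-holomorphic.

\begin{definition}
Let $Y\subset M$ be a closed analytic subset.
\begin{description}
\item[(i)] $\cF(Y)$ is the set of $\zeta\in V_\C$ such that $\pi^{-1}(Y)$
carries a c-holomorphic function $f\not\equiv0$ of weight $\zeta$.
\item[(ii)] A subset of $V_\C$ is {\bf small} if, for almost all $\xi\in iV$,
it is disjoint from the half-plane $\{\xi+z\ell:\Re z>0\}$.
\item[(iii)] A tempered section $s$ has {\bf infinite order along $Y$} if for
every $B\in\R$
\[ \sup_{y\in Y}\ \sum_{x\in\pi^{-1}(y),\ \tau(x)\leq0}
   |s(x)|^2e^{-2B\tau(x)}<\infty . \]
\end{description}
\end{definition}

By Grauert's semicontinuity theorem, applied on the weak normalization of
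$Y$, the set $\cF(Y)$ is analytic.

\begin{proposition}\label{dichotomy}
If $\cF(Y)$ is small, then every tempered section has infinite order
along $Y$.
\end{proposition}

\begin{proof}
{\bf Step 1:} Let $s$ be a tempered section of $\cL_c$. Put
$v=\kappa(\tau)s$ and $a=ie^c\lambda^{0,1}$. Then $\db v=e^\tau av+r$, with
$r$ supported in $\{0\leq\tau\leq1\}$. Fix a Sobolev space
$\mathcal H=H^m(M)\subset C^1(M)$. For $\xi\in iV$ and $\zeta=\xi+z\ell$, set
\[ \hat v(\xi,z)=\sum_{g\in\Gamma}g^*(e^{-\tau_\zeta}v), \]
and define $\hat r$ in the same way. By Parseval's identity, $\hat v$ is a
holomorphic function on $\{\Re z<A\}$ with values in
$L^2_{loc}(iV,\mathcal H)$, and $\hat r$ is entire in the same sense. In
particular, for almost every $\xi$ they are holomorphic in $z$ on these
domains. They satisfy
\begin{equation}\label{recursion}
(\db+\db\tau_\zeta)\,\hat v(\xi,z)=a\,\hat v(\xi,z-1)+\hat r(\xi,z).
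\end{equation}
Applying $D_\zeta=\operatorname{tr}_\omega i(\partial+\partial\tau_\zeta\wedge)$,
we obtain
\begin{equation}\label{continuation}
\hat v(\xi,z)=\Delta_\zeta^{-1}D_\zeta
 \bigl(a\,\hat v(\xi,z-1)+\hat r(\xi,z)\bigr).
\end{equation}
By Lemma \ref{basic} (i) and the analytic Fredholm theorem,
$\Delta_\zeta^{-1}$ is meromorphic in $z\in\C$ for each $\xi$. Hence, for
almost every $\xi$, formula \eqref{continuation} extends $\hat v(\xi,\cdot)$
meromorphically to $\C$, and \eqref{recursion} remains true.

\step2 For almost every $\xi$, the restriction $\hat v(\xi,\cdot)|_Y$ has no
poles.

Suppose that it has one. Subtracting a non-negative integer, we find a pole
$z_0$ of $\hat v|_Y$ such that $z_0-1$ is not a pole of $\hat v|_Y$. Let
$f\in\mathcal H$ be the most singular Laurent coefficient of $\hat v$ at
$z_0$ which does not vanish identically on $Y$. The right side of
\eqref{recursion}, restricted to the smooth part of $Y$, is regular at $z_0$.
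So $e^{\tau_\zeta}f$ is c-holomorphic on $\pi^{-1}(Y)$ for
$\zeta=\xi+z_0\ell$, and $\xi+z_0\ell\in\cF(Y)$.

Apply this argument first with $M$ in place of $Y$. If $k\geq2$, the line
$\xi+i\R\ell$ misses $2\pi i\Lambda$ for almost all $\xi$. For such $\xi$,
Lemma \ref{basic} (iii) shows that all poles of $\hat v$ have $\Re z>0$. If
$k=1$, the same is true because $A>0$. Returning to $Y$, we get $\Re z_0>0$.
As $\cF(Y)$ is small, this happens only for a null set of $\xi$.

\step3 Fix $\xi_0\in iV$ and $z_0\in\C$. Near $z_0$, the iteration of
\eqref{continuation} involves finitely many operators
$\Delta_{\xi+(z-j)\ell}$. Choose a small circle around $z_0$ on which they
are all invertible for $\xi=\xi_0$, and hence for $\xi$ near $\xi_0$. On this
circle $\hat v$ is bounded in $L^2$ over a neighbourhood of $\xi_0$. By Step
2 and Cauchy's formula, $\hat v|_Y$ is an entire function of $z$ with values
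in $L^2_{loc}(iV,C^0(Y))$.

Let $y\in Y$ and $x\in\pi^{-1}(y)$. For $\Re z<A$, the numbers
$e^{-z\tau(gx)}v(gx)$, $g\in\Gamma$, are the Fourier coefficients of
$\xi\mapsto e^{\tau_\xi(x)}\hat v(\xi,z)(y)$ on a fundamental domain of
$2\pi i\Lambda$. By analytic continuation this holds for all $z$. Bessel's
inequality at $z=B$ gives the required bound, uniformly in $y$.
\end{proof}

\section{Excluding infinite order}\label{S6}

Let $N=M\times\R$, with coordinate $t$ on $\R$. It is foliated by the images
of the maps $X\to N$, $x\mapsto(\pi(x),\tau(x)+c)$, and the leaves are
complex manifolds. In this section $d$ and $d^c$ act along the leaves. We
identify leafwise forms with $t$-dependent forms on $M$, so that
$d=d_M-\theta\wedge\partial_t$. Let $Z\subset M$ be an irreducible subvariety
of positive dimension.

\begin{lemma}\label{barrier}
Suppose that all tempered sections have infinite order along $Z$, and let
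$\epsilon>0$. Then for all sufficiently large $R$ there is a smooth function
$b$ on $N$, non-negative on $Z\times\R$, such that
\[ b=1\ \text{ near }Z\times(-\infty,-R],\qquad b=0\ \text{ for }t\geq0,
   \qquad dd^cb\leq\frac\epsilon R\,e^t\omega . \]
\end{lemma}

\begin{proof}
By Proposition \ref{sections}, there are finitely many tempered sections
$s_j$ without common zeros on a compact subset of $X$ which projects onto
$M$. Let $\rho\geq0$ be a smooth compactly supported function on $\R$, equal
to 1 on a large interval. Put
\[ \Phi(y,t)=\sum_j\sum_{x\in\pi^{-1}(y)}\rho(t-\tau(x))\,|s_j(x)|^2 . \]
The series converges locally with all derivatives, and $\Phi>0$ on
$M\times[-1,0]$. Along a leaf, each coefficient $\rho(t-\tau(x))$ is
constant, and it vanishes unless $|t-\tau(x)|\leq C$. Locally on a leaf
$e^t\omega$ has a potential, and a sum of functions with psh logarithm has
psh logarithm. Therefore $dd^c\log\Phi\geq-Ce^t\omega$.

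By hypothesis, $\Phi\leq C_Be^{2Bt}$ on $Z\times(-\infty,0]$ for each $B$.
Rescale $\Phi$ so that $\Phi\leq1$ there, and let $H=\kappa(t+1)\log\Phi$,
extended by zero for $t\geq0$. Then $dd^cH\geq-C_1e^t\omega$, with $C_1$
independent of $B$.

Choose a smooth concave function $\psi$ with $\psi(0)=0$, $0\leq\psi'\leq4$
and $\psi=1$ on $[\frac12,\infty]$. Fix $B>4C_1/\epsilon$ and set
$b=\psi(-H/(BR))$. For large $R$ we have $H\leq-BR$ on
$Z\times(-\infty,-R]$, and $b$ has all the stated properties.
\end{proof}

\begin{proposition}\label{finite}
Some tempered section does not have infinite order along $Z$.
\end{proposition}

\begin{proof}
Suppose the contrary. We define a capacity $q_R$ of the strip $0<t<R$ which
is $O(1/R)$, and then use Lemma \ref{barrier} to show that it cannot decay
so fast.

\step1 There is a closed positive current $S$ of bidimension $(1,1)$ on $M$,
supported in $Z$, with $\langle S,\omega\rangle=1$. This is Sullivan's
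argument \cite{Su}. Otherwise the Hahn--Banach theorem would separate the
compact convex set of positive currents of mass 1 supported in $Z$ from the
space of closed currents. This would give an exact 2-form $\Omega$ which is
taming at all points of $Z$. Then $\int_Z\Omega^{\dim Z}>0$, contrary to
Stokes' theorem.

Consider the measure $\nu=(S\wedge\omega)\otimes dt$ on $N$. For a leafwise
2-form $\beta$, let $\langle\beta\rangle$ be the density of $S\wedge\beta$
with respect to $S\wedge\omega$. All integrals below are taken with respect
to $\nu$. Since $S$ is closed, $\int\langle d\gamma\rangle=0$ for every
leafwise 1-form $\gamma$ which decays exponentially, with its first
derivatives, at both ends of $Z\times\R$.

Let $\mathcal D_0$ be the space of smooth real functions on $N$ which vanish
for large $t$ and are constant near $Z\times(-\infty,0]$. We call this
constant the {\em boundary value}. For $f,g\in\mathcal D_0$ and integers
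$R\geq0$, put
\[ E(f,g)=\int\langle df\wedge d^cg\rangle=-\int f\langle dd^cg\rangle,
   \qquad Q_R(f,g)=E(f,g)+\int e^{t-R}fg , \]
and $Q_R(f)=Q_R(f,f)$. The form $E$ is symmetric and non-negative, and its
second expression shows that it is closable in $L^2(e^t\nu)$. Let
$\mathcal D\subset L^2(e^t\nu)$ be the completion of $\mathcal D_0$ for the
equivalent norms $Q_R^{1/2}$. The boundary value extends continuously to
$\mathcal D$.

The chain rule and smooth approximation give the usual Markov property. If
$f\in\mathcal D$ and $\epsilon\geq0$, then $g=(f-\epsilon)^+$ lies in
$\mathcal D$, with $E(g,g)\leq E(f,f)$ and $E(f,g)\geq0$.

\step2 Here we use exactness. Fix $\delta\in(0,1)$ so close to 1 that the
$(1,1)$-part of $d\lambda-\delta\theta\wedge\lambda$ is at least $\omega/2$.
Since $d(e^{\delta t}\lambda)=e^{\delta t}(d\lambda-\delta\theta\wedge\lambda)$,
for $f\in\mathcal D_0$ we have
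\[ \frac12\int e^{\delta t}f^2
  \leq\int f^2\langle d(e^{\delta t}\lambda)\rangle
  =-2\int e^{\delta t}f\langle df\wedge\lambda\rangle . \]
By the Cauchy--Schwarz inequality,
$\int e^{\delta t}f^2\leq C\int e^{\delta t}\langle df\wedge d^cf\rangle$.
Applying this to $\kappa(t-R)f$, for $R\geq1$, gives
$\int_{t\leq R}e^{\delta(t-R)}f^2\leq CQ_R(f)$. Hence, for all
$f\in\mathcal D$ and $D\geq0$,
\begin{equation}\label{hardy}
\int_{t\leq R-D}e^{t-R}f^2\leq Ce^{-(1-\delta)D}Q_R(f),
\end{equation}
with $C$ independent of $R$ and $D$.

\step3 Let $\chi_R$ be the minimizer of $Q_R$ among the elements of
$\mathcal D$ with boundary value 1. It is $Q_R$-orthogonal to all elements
with boundary value 0, and $\chi_R\geq0$ by the Markov property. Put
\[ q_R=Q_R(\chi_R)>0,\qquad m_R=\int e^{t-R}\chi_R^2 . \]
The sequence $q_R$ is non-increasing, and the test function $\kappa(4t/R-1)$
shows that $q_R\leq C/R$. Using $\chi_R$ as a test function for $Q_{R-1}$ and
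$Q_{R+1}$, we get
\begin{equation}\label{diff}
\tfrac12(q_{R-1}-q_R)\leq m_R\leq2(q_R-q_{R+1}).
\end{equation}
For integers $1\leq D\leq R$, orthogonality gives
\begin{equation}\label{orth}
Q_R(\chi_{R-D}-\chi_R)=Q_R(\chi_{R-D})-q_R\leq q_{R-D}-q_R .
\end{equation}
It also gives $q_R=Q_R(\chi_R,\kappa(t-j))$ for $j\geq1$. As $j\to\infty$,
the term $E(\chi_R,\kappa(t-j))=-\int\chi_R\langle dd^c\kappa(t-j)\rangle$
tends to 0, because $\int e^t\chi_R^2<\infty$. Thus
\begin{equation}\label{flux}
q_R=\int e^{t-R}\chi_R .
\end{equation}

\step4 We claim that for each fixed $D$,
\begin{equation}\label{top}
\int_{t\geq R-D}e^{t-R}\chi_R^2=o(q_R/R)\qquad(R\to\infty).
\end{equation}
Let $\epsilon>0$. For large $R$, translating the function of Lemma
\ref{barrier} gives $b\in\mathcal D_0$ with boundary value 1, such that
$b\geq0$ on $Z\times\R$, $b=0$ for $t\geq R-D$, and
$\langle dd^cb\rangle\leq\frac\epsilon Re^{t-R}$. Put $f=\chi_R-b$ and
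$g=(f-\epsilon/R)^+$. The boundary value of $g$ is 0, so
\[ 0=Q_R(\chi_R,g)=E(f,g)+E(b,g)+\int e^{t-R}(b+f)g
   \geq\int e^{t-R}\Bigl(f-\frac\epsilon R\Bigr)g=\int e^{t-R}g^2 . \]
Hence $\chi_R\leq\epsilon/R$ almost everywhere on $\{t\geq R-D\}$. Together
with \eqref{flux}, this proves \eqref{top}.

\step5 By \eqref{hardy} and \eqref{top},
$\limsup m_R/q_R\leq Ce^{-(1-\delta)D}$ for every $D$. So $m_R/q_R\to0$, and
\eqref{diff} gives
\begin{equation}\label{ratio}
q_{R-1}/q_R\to1 .
\end{equation}
Now write $\chi_R=\chi_{R-D}+(\chi_R-\chi_{R-D})$. By \eqref{hardy},
\eqref{orth} and \eqref{diff},
\begin{align*}
\int_{t\leq R-D}e^{t-R}\chi_R^2
 &\leq2e^{-D}m_{R-D}+2Ce^{-(1-\delta)D}(q_{R-D}-q_R)\\
 &\leq C_2e^{-(1-\delta)D}(q_{R-D}-q_R),
\end{align*}
with $C_2$ independent of $R$ and $D$. Fix $D\geq1$ such that
$C_2De^{-(1-\delta)D}\leq\frac18$. Adding \eqref{top} and using
\eqref{diff}, we find
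\[ \tfrac12(q_{R-1}-q_R)\leq\frac1{8D}(q_{R-D}-q_R)+o(q_R/R). \]
Sum this over $R>R_0$. The sum of the $q_{R-D}-q_R$ equals
$q_{R_0+1-D}+\dots+q_{R_0}$, which is at most $2Dq_{R_0}$ for large $R_0$, by
\eqref{ratio}. We conclude that
\[ q_{R_0}=o\Bigl(\sum_{R>R_0}q_R/R\Bigr)\qquad(R_0\to\infty). \]
On the other hand, the positive sequence $\sqrt R\,q_R$ tends to 0. So there
are arbitrarily large $R_0$ such that $\sqrt R\,q_R\leq\sqrt{R_0}\,q_{R_0}$
for all $R\geq R_0$. For these, $\sum_{R>R_0}q_R/R\leq2q_{R_0}$, a
contradiction.
\end{proof}

\section{Construction of the potential}\label{S7}

\subsection{Passing to a $\Z$-cover}

For a $\Z$-cover $X'\to M$ with generator $\gamma$, we denote the preimage of
a set $Y\subset M$ by $Y'$.

\begin{proposition}\label{cyclic}
There is a $\Z$-cover $X'\to M$ with the following properties.
\begin{description}
\item[(a)] $X'$ has no compact subvarieties of positive dimension.
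\item[(b)] For each non-empty closed analytic set $Y\subset M$ there is a
c-holomorphic function $f\not\equiv0$ on $Y'$ such that
$f\circ\gamma=\rho f$, with $|\rho|>1$.
\end{description}
\end{proposition}

\begin{proof}
{\bf Step 1:} For non-empty $Y$, the set $\cF(Y)$ is not small. If
$\dim Y>0$, this follows from Propositions \ref{dichotomy} and \ref{finite}.
If $Y$ is finite, then $\cF(Y)=V_\C$.

\step2 There are finitely many irreducible analytic sets $W_j\subset V_\C$,
none of them small, such that each $\cF(Y)$, $Y\neq\emptyset$, contains one
of them.

Put $Y_0=M$. Given $Y_j\neq\emptyset$, let $W_j$ be an irreducible component
of $\cF(Y_j)$ which is not small. By Grauert's theorem, near a general point
$\zeta_j\in W_j$ the c-holomorphic functions of weight $\zeta\in W_j$ on
$\pi^{-1}(Y_j)$ form a holomorphic vector bundle. Take a local section
$f_\zeta$ of this bundle with $f_{\zeta_j}\not\equiv0$, and let
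$Y_{j+1}\subsetneq Y_j$ be the zero set of $f_{\zeta_j}$. This chain of
compact analytic sets reaches the empty set.

Given $Y$, choose $j$ with $Y\subset Y_j$ and $Y\not\subset Y_{j+1}$. Then
$f_\zeta$ does not vanish identically over $Y$ for $\zeta$ near $\zeta_j$. So
$\cF(Y)$ contains an open subset of $W_j$, and hence all of $W_j$.

\step3 A locally closed complex submanifold of $V_\C$ of positive codimension
meets $iV$ in a null set. If $W_j$ had codimension at least 2, then
$W_j+\C\ell$ would be covered by countably many such submanifolds, and $W_j$
would be small. So $W_j$ is either $V_\C$ or a hypersurface. In the second
case there is $\xi_j\in iV\setminus W_j$ such that $\xi_j+z\ell\in W_j$ for
some $z$ with $\Re z>0$, and this is an isolated point of intersection.

Choose $\ell'\in\Lambda\otimes\Q$ close to $\ell$, and
$\xi_j'\in2\pi i\Lambda\otimes\Q$ close to $\xi_j$. By Hurwitz's theorem,
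$\xi_j'+z_j\ell'\in W_j$ for some $z_j$ with $\Re z_j>0$. (If $W_j=V_\C$,
take $\xi'_j=0$ and $z_j=1$.) Let $X'=X/\ker\ell'$, and let $\gamma$ be the
generator with $\ell'(\gamma)>0$. If $f$ has weight $\xi'_j+z_j\ell'$, then a
suitable power $f^p$ has weight $pz_j\ell'$ and descends to $X'$. This
proves (b).

Since $\ell'$ is close to $\ell$, the exact form $d(e^{\tau_{\ell'}}\lambda)$
on $X'$ is taming. This proves (a).
\end{proof}

\subsection{Induction on subvarieties}

Fix such a cover and a number $a>1$. In this subsection a function $\phi$ is
called {\em automorphic} if $\phi\circ\gamma=a\phi$. Inequalities involving
$dd^c$ on $Y'$ are understood after pull-back to every holomorphic disc in
$Y'$. A continuous function $\phi$ on $Y'$ is {\em strictly psh} if locally
$dd^c\phi\geq\epsilon\omega$ for some $\epsilon>0$. The next lemma is an
equivariant form of Richberg's smoothing \cite{R}.

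\begin{lemma}\label{smoothing}
If $Y'$ carries a continuous, positive, strictly psh automorphic function
$\phi$, then there is a smooth one on $U'$ for some neighbourhood $U$ of $Y$
in $M$.
\end{lemma}

\begin{proof}
A continuous function which is subharmonic on all holomorphic discs in a
complex space is locally the restriction of a psh function
\cite[Theorem 5.3.1]{FN}. By convolution and Dini's theorem, $\phi$ is
therefore locally a uniform limit on $Y'$ of smooth functions with
$dd^c\geq\epsilon\omega$ on a ball in $X'$. Adding small quadratic terms, we
get finitely many coordinate balls $B_j\subset X'$ and smooth strictly psh
functions $\psi_j$ near $\bar B_j$, positive on $Y'\cap\bar B_j$, such that
the sets $\frac12B_j$ project to a cover of $Y$ and
\[ \psi_j>\phi\ \text{ on }Y'\cap\tfrac12\bar B_j,\qquad
   \psi_j<\phi\ \text{ on }Y'\cap\partial B_j . \]
On $\gamma^m(B_j)$ take the function $a^m\psi_j\circ\gamma^{-m}$. At each
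point, form the regularized maximum
\[ \int\max_l(h_lx_l)\prod_l\vartheta(h_l)\,dh_l \]
of the values $x_l$ of the functions whose balls contain that point. Here
$\vartheta$ is a smooth probability density supported very close to 1. This
expression is smooth, convex, non-decreasing and homogeneous of degree 1 in
the positive variables $x_l$. Near $Y'$, a function makes no contribution
close to the boundary of its ball. So the result is smooth, positive,
strictly psh and automorphic over a neighbourhood of $Y$.
\end{proof}

\begin{theorem}\label{potential}
Let $(M,\theta,\omega)$ be a compact exact LCK manifold, with $n\geq3$ or of
LCK rank 1. Then there is a $\Z$-cover $X'\to M$ which, for every $a>1$,
carries an LCK potential $\phi$ with $\phi\circ\gamma=a\phi$.
\end{theorem}

\begin{proof}
Take $X'$ from Proposition \ref{cyclic}. We show by Noetherian induction that
every closed analytic set $Y\subset M$ satisfies the hypothesis of Lemma
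\ref{smoothing}. The case $Y=M$ gives the theorem.

\step1 Take $f$ as in Proposition \ref{cyclic} (b), and $p>0$ with
$|\rho|^p=a$. Let $Y_1\subsetneq Y$ be the zero set of $f$. By induction and
Lemma \ref{smoothing}, there is a smooth, positive, strictly psh automorphic
function $\phi_1$ over a neighbourhood of $\bar U$, for some open
$U\supset Y_1$. Multiply $f$ by a constant so that $|f|^p>\phi_1$ over
$Y\cap\partial U$. Define $\phi_2$ on $Y'$ as $\max(\phi_1,|f|^p)$ over $U$,
and as $|f|^p$ elsewhere. (If $Y_1$ is empty, take $U=\emptyset$.)

The function $\phi_2$ is continuous, positive, psh and automorphic. It is
strictly psh off the preimage of the compact set
$Y_2=\{\phi_2=|f|^p\}\subset Y\setminus Y_1$.

\step2 For $w\in\C^*$, let $F_w=\{f=w\}\subset Y'$. The map
$\phi_2:Y'\to(0,\infty)$ is proper, and $\phi_2\geq|w|^p$ on $F_w$. So
$\phi_2$ is an exhaustion of $F_w$, strictly psh outside the compact set
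$F_w\cap Y_2'$. By \cite{N}, a space with such an exhaustion is a proper
modification of a Stein space at finitely many points. By Proposition
\ref{cyclic} (a), $F_w$ is itself Stein. Hence it has a Stein neighbourhood
in $X'$ \cite{Si}. In particular, there is $\psi_w\in C_c^\infty(X')$ which
is strictly psh near $F_w\cap Y_2'$.

\step3 The map $f:Y_2'\to\C^*$ is proper. So there is a real function
$\sigma_w\in C_c^\infty(\C^*)$ with $\sigma_w(w)=1$, such that $\psi_w$ is
strictly psh near $Y_2'\cap f^{-1}(\operatorname{supp}\sigma_w)$. The
function $\Psi_w=\sigma_w(f)^2\psi_w$ has compact support in
$Y'\setminus Y_1'$. Estimating the mixed terms by the Cauchy--Schwarz
inequality, we get
\begin{align*}
dd^c\Psi_w&\geq-C\omega-C\,i\,df\wedge d\bar f&&\text{on }Y',\\
dd^c\Psi_w&\geq C^{-1}\sigma_w(f)^2\omega-C\,i\,df\wedge d\bar f
 &&\text{near }Y_2' .
\end{align*}
Choose finitely many $w_j$ such that the sets $\{\sigma_{w_j}\neq0\}$ cover
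$\C^*/\langle\rho\rangle$, and put
\[ \Psi=C_3|f|^p+\sum_j\sum_{m\in\Z}a^{-m}\,\Psi_{w_j}\circ\gamma^m . \]
The sum is locally finite, and $\Psi$ is automorphic. Where $f\neq0$ we have
$dd^c|f|^p=\frac{p^2}4|f|^{p-2}\,i\,df\wedge d\bar f$. Therefore, for large
$C_3$, the function $\Psi$ is strictly psh over a neighbourhood of $Y_2$ in
$Y$, and satisfies $dd^c\Psi\geq-C\phi_2\omega$ on all of $Y'$. Over the
compact complement of this neighbourhood, $\phi_2$ is strictly psh. So
$\phi_2+\epsilon\Psi$ is positive and strictly psh on $Y'$ for small
$\epsilon>0$.
\end{proof}

\section{The set of Lee classes}

\subsection{The set of Lee classes on exact LCK manifolds}

We now come to the main result.

\begin{theorem}\label{main}
Let $(M,\theta,\omega)$ be a compact LCK manifold, $\dim_\C M\geq2$, whose
Morse--Novikov class $[\omega]\in H^2_\theta(M)$ vanishes. Then
\[ H^1(M,\C)=H^{1,0}(M)\oplus\overline{H^{1,0}(M)}\oplus\langle\theta\rangle . \]
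Let $\mu:H^1(M,\R)\to\R$ be the linear map which vanishes on the first two
summands and has $\mu([\theta])=1$. For $\xi\in H^1(M,\R)$, the following are
equivalent:
\begin{description}
\item[(i)] $\mu(\xi)>0$;
\item[(ii)] $\xi$ is the Lee class of an LCK structure with potential;
\item[(iii)] $\xi$ is the Lee class of an exact LCK structure;
\item[(iv)] $\xi$ is the Lee class of an LCK structure.
\end{description}
In particular, $[\theta]$ itself is the Lee class of an LCK structure with
potential.
\end{theorem}

\begin{proof}
{\bf Step 1:} We find a class $\xi_0$ such that $H^1(M,\R)=K\oplus\R\xi_0$
and all classes in $K+\R^{>0}\xi_0$ satisfy (ii).

If $n\geq3$, this follows from Theorem \ref{potential} and Theorem
\ref{known} (iii).

If $n=2$ and $b_1(M)=1$, then the LCK rank is 1, and $K=0$ by Theorem
\ref{known} (i). As $a$ runs through $(1,\infty)$, Theorem \ref{potential}
gives an open half-line of Lee classes of structures with potential.

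Let $n=2$ and $b_1(M)>1$. The surface $M$ is not K\"ahler by Vaisman's
theorem \cite{Va}, and it is minimal by Lemma \ref{nontrivial}. By Kodaira's
classification it is a Kodaira surface or a properly elliptic surface with
odd $b_1$. These surfaces admit Vaisman metrics \cite{Be}, so Theorem
\ref{known} (iii) applies again.

\step2 Let $\xi$ be any Lee class. By Theorem \ref{known} (i) and (ii), it
lies neither in $K$ nor in $K-\R^{>0}\xi_0$. So it lies in
$K+\R^{>0}\xi_0$. Applied to $\xi=[\theta]$, this gives the decomposition of
$H^1(M,\C)$ and shows that $K+\R^{>0}\xi_0=\{\mu>0\}$. We have proved
(iv)$\Rightarrow$(i)$\Rightarrow$(ii). The implications
(ii)$\Rightarrow$(iii)$\Rightarrow$(iv) are clear.
\end{proof}

\subsection{Topological applications}

The first corollary is an analogue, in all dimensions, of the dichotomy found
for surfaces in \cite{AD}. Hopf manifolds and Inoue surfaces show that both
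cases occur.

\begin{corollary}
Let $M$ be a compact LCK manifold which fibres smoothly over a circle. Then
its set of Lee classes is either an open half-space, or is contained in a
proper real analytic subset of $H^1(M,\R)$. The first case occurs exactly
when $M$ admits an LCK structure with potential. If $b_1(M)=1$, the set of
Lee classes is an open half-line or is finite.
\end{corollary}

\begin{proof}
The jumping locus $\Sigma=\{\xi:H^2_\xi(M)\neq0\}$ is real analytic. By the
Wang sequence, it meets the line spanned by the class of the fibration in a
finite set. If some Lee class lies outside $\Sigma$, Theorem \ref{main}
applies.
\end{proof}

\begin{corollary}\label{homotopy}
Let $M$ be a compact LCK manifold which is homotopy equivalent to a
nilmanifold, or to $S^1\times P$ for a finite complex $P$ with $b_1(P)=0$.
Then $M$ admits an LCK structure with potential, and its Lee classes form an
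open half-space.
\end{corollary}

\begin{proof}
In both cases $H^*_\xi(M)=0$ for all $\xi\neq0$. For $S^1\times P$ this is
the K\"unneth formula. A nilmanifold is a principal circle bundle over a
nilmanifold of smaller dimension. If $\xi$ is non-zero on the fibre, the
twisted cohomology of the fibre vanishes. Otherwise $\xi$ comes from the
base, and we use induction and the Gysin sequence.
\end{proof}

\begin{corollary}\label{nil}
Let $M$ be the quotient of a simply connected nilpotent Lie group $G$ of
dimension $2n\geq4$ by a lattice. Suppose that $M$ admits a complex
structure, not necessarily invariant, and an LCK metric with non-zero Lee
class. Then $G$ is the product of $\R$ with the Heisenberg group of dimension
$2n-1$.
\end{corollary}

\begin{proof}
Bazzoni \cite{Ba} proved this for nilmanifolds carrying a Vaisman structure,
invariant or not. By the proof of Corollary \ref{homotopy}, the LCK structure
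on $M$ is exact. If $n=2$, then $b_1(M)>1$, and we saw in the proof of
Theorem \ref{main} that $M$ admits a Vaisman metric. If $n\geq3$, Theorem
\ref{potential} gives an LCK potential on a $\Z$-cover. By \cite{OV2}, the
complex structure can then be deformed to one which admits a Vaisman metric.
\end{proof}

\end{document}
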